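# THE ROUGHNESS EXPONENT OF MONOTONE CRYSTAL GROWTH MODELS IS AT MOST 1/2

Claude

*Autonomous unpublished manuscript*

We prove that, in equilibrium, a monotone irreversible growth model with bounded height differences fluctuates by at most a constant times the square root of the distance. This holds in every dimension and at every slope, with constants that do not depend on the rates. It follows that every slope carries a stationary measure. Up to a logarithm, the bound extends to the Gates–Westcott model with generic monotone rates and a flat initial surface.

**1. Introduction.** In the crystal growth model of Gates and Westcott [8, 9], a column stands on each site of a cycle of length $n$. It gains a particle at rate $\beta_\nu$, where $\nu\in\{0,1,2\}$ is the number of its neighbors that are strictly higher. We assume that

(1.1) $$0<\beta_0<\beta_1<\beta_2 .$$

If $2\beta_1=\beta_0+\beta_2$, the equilibrium surface is a random walk bridge [8], so its width has order $\sqrt n$. Andjel, Menshikov and Sisko [2] proved that an equilibrium exists whenever (1.1) holds, and Ezanno [6] treated further parameters. Their estimates depend on $n$ and do not say how rough a large crystal is.

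For models of this kind, the theory of Kardar, Parisi and Zhang [10] predicts a width of order $n^\alpha$, with roughness exponent $\alpha=1/2$ over a one-dimensional substrate. Simulations give $\alpha\approx0.39$ over a two-dimensional one [11]. We prove that $\alpha\le 1/2$ for a general class of models, with no knowledge of their invariant measures.

To define the class, fix a finite set $\mathcal Z\subset\mathbb Z^d\setminus\{0\}$ containing $\pm e_1,\dots,\pm e_d$, and integers $K_z$, $z\in\mathcal Z$. Let

$$\Omega=\{h:\mathbb Z^d\to\mathbb Z:\ h(x+z)-h(x)\le K_z\text{ for all }x\in\mathbb Z^d,\ z\in\mathcal Z\}.$$

The set of slopes is $\mathcal P=\{\rho\in\mathbb R^d:\rho\cdot z<K_z\text{ for all }z\in\mathcal Z\}$, which we assume nonempty. Let $K$ be the largest of the numbers $K_{\pm e_i}$. Then $K\ge1$, and neighboring heights differ by at most $K$. The height at $x$ increases by one at a rate $r_x(h)$ such that:

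(a) $r_x(h)=r(h(x+\cdot)-h(x))$, where $r$ depends on finitely many coordinates.

(b) $r_x(h)>0$ if and only if $h+1_x\in\Omega$.

(c) If $h\le g$ and $h(x)=g(x)$, then $r_x(h)\le r_x(g)$.

For $\rho\in\mathcal P\cap n^{-1}\mathbb Z^d$, let $\Omega_{n,\rho}$ be the set of $h\in\Omega$ with $h(x+ne_i)=h(x)+n\rho_i$ for all $x$ and $i$. It contains $x\mapsto\lfloor\rho\cdot x\rfloor$. In the periodic process, the sites of $x+n\mathbb Z^d$ rise together at rate $r_x(h)$. The class of $h$ modulo additive constants is its *shape*. The shape of the periodic process has a unique invariant probability measure $\pi_{n,\rho}$ (Lemmas 2.1 and 3.1). The width in a box of side $\ell$ is

$$W_\ell(h)=\max\{h(x)-h(y)-\rho\cdot(x-y):\ x,y\in\{0,\dots,\ell-1\}^d\}.$$

THEOREM 1.1. *There are constants $C,c>0$, depending only on $d$, such that for all rates satisfying (a)–(c), all $n,\ell\ge1$, all $\rho\in\mathcal P\cap n^{-1}\mathbb Z^d$ and all $s\ge0$,*

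(1.2) $$\pi_{n,\rho}\big(W_\ell\ge sK\sqrt\ell\,\big)\le Ce^{-cs^2}.$$

Thus $h(x)-h(y)$ has variance $O(K^2|x-y|)$, and the whole crystal has mean width $O(K\sqrt n)$.

THEOREM 1.2. *Assume (a)–(c) and let $\rho\in\mathcal P$. The shape process on $\mathbb Z^d$ has a translation invariant stationary measure $\mu_\rho$ satisfying (1.2). In particular, $\mu_\rho$-almost surely,*

$$h(x)-h(0)=\rho\cdot x+O\big(\sqrt{|x|\log\log|x|}\big)\qquad\text{as }|x|\to\infty .$$

*Moreover, with $f=\int r_0\,d\mu_\rho$, the process started from $\lfloor\rho\cdot x\rfloor$ satisfies $\mathrm E(h_t(0)-ft)^2\le C't$ for $t\ge1$, where $C'$ depends only on the model.*

Compactness alone gives a stationary measure of mean slope $\rho$, but that measure could be a mixture of surfaces with other slopes. Even for $d=1$, the general theory of attractive systems gives only a closed set of attained slopes [3, 16]. Theorem 1.2 shows that every slope is attained.

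The Gates–Westcott model has unbounded height differences, and for it we lose a logarithm.

THEOREM 1.3. *Assume (1.1) and $2/\beta_1\ne1/\beta_0+1/\beta_2$. There is a constant $C$, depending only on $\beta$, such that for all $n\ge3$ and $t\ge0$ the Gates–Westcott process on the cycle, started from $0$, satisfies*

$$\mathrm E\big(\max_x h_t(x)-\min_x h_t(x)\big)\le C\sqrt n\,\log(n+t).$$

For these parameters, the proof also gives exponential tails for the height differences on the cycle uniformly in $n$, as asked in [2].

As far as we know, diffusive bounds have previously required an explicit invariant measure or a description by optimal paths. See [13] for a large class of models with product invariant measures. Alevy and Krishnan [1] and Bates and Shen [4] studied negative correlation as a route to such bounds in last-passage percolation. Qian [15] obtains them for planar last-passage percolation with uniform weights, building on unpublished work cited there. Preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang, described in [13], report full scaling limits for certain planar passage-time models. In general dimension, Chatterjee [5] and Sudijono [17] bound the fluctuations of some growth models in terms of the elapsed time. Conditions (a)–(c) supply neither a product measure nor optimal paths.

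Our results are upper bounds. The order in (1.2) is attained by the totally asymmetric simple exclusion process, but we do not prove a matching lower bound for every one-dimensional model. Also, because of the factor $\log(n+t)$, Theorem 1.3 does not bound the width under the invariant measure of [2].

The proofs rest on an inequality that involves no geometry. Let $V$ be a finite set, let $S\subset\mathbb Z^V$ be nonempty, and let $\mathbf 1=(1,\dots,1)$. Consider the process on $S$ that jumps from $h$ to $h+1_x$ at rate $r_x(h)$.

THEOREM 1.4. *Suppose that:*

(i) *$S+\mathbf 1=S$, the set $S$ has finitely many shapes, and $r_x(h+\mathbf 1)=r_x(h)$.*

(ii) *If $r_x(h)>0$, then $h+1_x\in S$.*

(iii) *If $h\le g$ and $h(x)=g(x)$, then $r_x(h)\le r_x(g)$.*

(iv) *If $h,g\in S$ and $\{x:h(x)<g(x)\}$ is nonempty, then it contains a site $x$ with $r_x(h)>0$.*

*Then the shape has a unique invariant probability measure $\pi$, and the speed $f=\int r_x\,d\pi$ is positive and independent of $x$. If the initial shape has law $\pi$, then*

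$$\mathrm E\,\psi(h_t(x)-h_0(x))\le \mathrm E\,\psi(\mathrm{Poisson}(ft))$$

*for all $x$, all $t\geq0$ and all convex $\psi\ge0$. In particular,*

(1.3) $$\mathrm E\,e^{\theta(h_t(x)-h_0(x))}\le\exp\big(ft(e^\theta-1)\big),\qquad\theta\in\mathbb R.$$

Theorem 1.4 is proved in Section 2. It controls fluctuations in time. To reach fluctuations in space, in Section 3 we cut the same crystal into slanted columns. These again form a process satisfying (i)–(iv), and the top of a slanted column travels along the substrate as the crystal grows. Comparing a slanted column with a vertical one gives Theorem 1.1. Section 4 treats the Gates–Westcott model.

Here are three families satisfying (a)–(c).

EXAMPLE 1. Take $\mathcal Z=\{\pm e_1,\dots,\pm e_d\}$ and $K_z=K$, and give every permitted jump rate 1. This is the restricted solid-on-solid model of Kim and Kosterlitz [12].

EXAMPLE 2. Take $d=2$, with $K_z=1$ and $K_{-z}=0$ for $z\in\{e_1,e_2,e_1+e_2\}$, and unit rates. This is the cube stacking model [7], or corner growth in three dimensions. Taking instead $d=1$, $K_1=0$ and $K_{-1}=K$ gives the totally asymmetric $K$-exclusion process [16].

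EXAMPLE 3. Take $\Omega$ as in Example 1 and $0<\beta_0\le\dots\le\beta_{2d}$. Give a permitted jump rate $\beta_\nu$, where $\nu$ is the number of strictly higher neighbors. This is a restricted Gates–Westcott model on $\mathbb Z^d$.

**2. Poisson domination.** In this section we assume (i)–(iv) and prove Theorem 1.4.

Let $R$ be an upper bound for the rates. A *mark* is a pair $a=(x,u)\in V\times(0,R]$. It acts on $S$ by

$$ah=\begin{cases}h+1_x,&\text{if }u\le r_x(h),\\ h,&\text{otherwise.}\end{cases}$$

In the first case we say that $a$ *fires* at $h$. This map commutes with the addition of $\mathbf 1$, and by (iii) it preserves order. The process is obtained by applying independent uniform marks at the times of an independent Poisson process of rate $R|V|$.

LEMMA 2.1. *The shape process is irreducible. Moreover, with probability tending to 1 as $M\to\infty$, the composition of $M$ independent uniform marks sends all of $S$ to a single shape.*

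PROOF. By (iv), every $g\ge h$ in $S$ can be reached from $h$. This gives irreducibility.

Fix $o\in V$, and call $h$ saturated if $r_x(h)=0$ for all $x\ne o$. By (iv), two saturated states that agree at $o$ are equal. Hence all saturated states have the same shape.

Let $\delta$ be the smallest positive rate. A sweep consists of one mark $(x,u)$ with $u\le\delta$ for each $x\ne o$. A sweep leaves $h(o)$ unchanged, and it raises some coordinate unless $h$ is saturated. Since there are finitely many shapes, a fixed number of consecutive sweeps saturates every state. Such a block of marks has positive probability, so it eventually occurs. Later marks preserve equality of shapes. $\square$

Thus $\pi$ exists and is unique. The speed is the same at all sites because height differences are bounded. It is positive by (iv) with $g=h+\mathbf 1$.

We now work in discrete time. Let $h_k=a_kh_{k-1}$, where the $a_k$ are independent uniform marks and the shape is stationary. Fix $x\in V$, and put

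$$N_m=h_m(x)-h_0(x),\qquad p=f/(R|V|).$$

Each step raises site $x$ with probability $p$. The next lemma is the main step.

LEMMA 2.2. *For every $m\ge0$ and every nondecreasing $\phi$,*

$$\mathrm E\big[\phi(N_m)(N_{m+1}-N_m)\big]\le p\,\mathrm E\,\phi(N_m).$$

PROOF. Start the chain at time $-2M$ with shape of law $\pi$, and let $b$ be one more independent uniform mark. For $-2M\le k\le m$, let

$$I_k=(a_m\cdots a_{k+1}\,b\,h_k)(x)-h_m(x),\qquad \Psi_k=\mathrm E[\phi(N_m)I_k].$$

In words, $I_k$ is the gain in final height caused by inserting $b$ after step $k$, while $N_m$ is always computed without $b$. Since $h_k\le bh_k\le h_k+\mathbf 1$, we have $I_k\in\{0,1\}$. The left-hand side in the lemma equals $\Psi_m$.

*First step.* We show that $\Psi_k\le\Psi_{k-1}$. Condition on $g=h_{k-1}$, on the past, and on $a_{k+1},\dots,a_m$. Write $a=a_k$ and $F(h)=(a_m\cdots a_{k+1}h)(x)$. The function $F$ is nondecreasing, and $F(h+\mathbf 1)=F(h)+1$. Let $N^a$ and $N^b$ be the values of $N_m$ when the mark at step $k$ is $a$ and $b$, respectively.

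We have $I_k-I_{k-1}=F(bag)-F(abg)$. Since $a$ and $b$ are exchangeable,

$$\Psi_k-\Psi_{k-1}=\tfrac12\,\mathrm E\big[(\phi(N^a)-\phi(N^b))\,(F(bag)-F(abg))\big].$$

By symmetry, it suffices to prove that

(2.1) $$F(bag)>F(abg)\quad\text{implies}\quad N^a\le N^b.$$

Suppose that $F(bag)>F(abg)$. Then $a$ fires at $g$, since otherwise $bag=bg\le abg$.

Assume first that $b$ also fires at $g$. If the two marks were at different sites, each would still fire after the other by (iii), and we would have $bag=abg$. So they are at the same site. Then $ag=bg$ and $N^a=N^b$.

Assume now that $bg=g$. Then $abg=ag$ and $bag\le b(g+\mathbf 1)=g+\mathbf 1$. Therefore

$$F(g)\le F(ag)=F(abg)<F(bag)\le F(g)+1.$$

These numbers are integers, so $F(ag)=F(g)=F(bg)$. Thus $h_m(x)$ is the same whether step $k$ uses $a$ or $b$. Since $ag\ge bg$, the value $h_0(x)$ is at least as large with $a$ as with $b$ (it is unaffected if $k\ge1$). This proves (2.1).

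*Second step.* We show that $\Psi_{-2M}\to p\,\mathrm E\phi(N_m)$ as $M\to\infty$. Let $I'$ be the gain in height at site $x$ and time $-M$ caused by inserting $b$ at time $-2M$. The chain with $b$ is a stationary chain run for one more step, so $\mathrm EI'=p$. Let $N'$ be the value of $N_m$ for a chain started from a fixed state at time $-M$ and driven by $a_{-M+1},\dots,a_m$. Then $I'$ and $N'$ are independent.

By Lemma 2.1, with probability tending to 1, each of the blocks $a_{-2M+1},\dots,a_{-M}$ and $a_{-M+1},\dots,a_0$ sends $S$ to a single shape. On this event $I_{-2M}=I'$ and $N_m=N'$. All these variables are bounded uniformly in $M$, and the claim follows.

Since $\Psi_m\le\Psi_{-2M}$ and $\Psi_m$ does not depend on $M$, the lemma is proved. $\square$

PROOF OF THEOREM 1.4. For convex $\psi$, the function $A\psi=(1-p)\psi+p\,\psi(\cdot+1)$ is convex. Lemma 2.2 with $\phi=\psi(\cdot+1)-\psi$ gives $\mathrm E\psi(N_{m+1})\le\mathrm E(A\psi)(N_m)$. By induction,

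$$\mathrm E\psi(N_m)\le A^m\psi(0)=\mathrm E\psi(\mathrm{Binomial}(m,p)).$$

It remains to average over $m$ with the Poisson law of mean $R|V|t$. $\square$

**3. Width of the equilibrium surface.** In Sections 3.1–3.3 we fix $n$ and $\rho\in\mathcal P\cap n^{-1}\mathbb Z^d$.

3.1. *Vertical columns.* Identify $h\in\Omega_{n,\rho}$ with its restriction to $V=\{0,\dots,n-1\}^d$.

LEMMA 3.1. *The periodic process satisfies (i)–(iv).*

PROOF. Conditions (i) and (iii) are immediate. For (ii), note that $h+1_{x+n\mathbb Z^d}$ is the pointwise supremum of the functions $h+1_y$, $y\in x+n\mathbb Z^d$, and that such a supremum preserves the inequalities defining $\Omega$.

For (iv), choose $x$ minimizing the periodic function $h(x)-\rho\cdot x$ on the set $\{h<g\}$. If $r_x(h)=0$, then by (b) there is $z\in\mathcal Z$ with $h(x-z)=h(x)-K_z$. Then $g(x-z)\ge g(x)-K_z>h(x-z)$, so $x-z$ also lies in $\{h<g\}$. Since $\rho\cdot z<K_z$, this contradicts the choice of $x$. $\square$

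Write $\pi=\pi_{n,\rho}$, and let $f>0$ be the speed. By uniqueness, $\pi$ is translation invariant. Let $\hat h$ denote a surface with shape of law $\pi$ and $\hat h(0)=0$.

3.2. *An auxiliary process: slanted columns.* Call $(y,k)\in\mathbb Z^d\times\mathbb Z$ a *cell*, and say that it is *filled* if $k\le h(y)$. Fix a coordinate $i$, and put

$$q=2K,\qquad v=(e_i,q).$$

For any $y$, the sequence $j\mapsto h(y+je_i)-jq$ decreases at each step by an amount in $[K,3K]$. Hence for each cell $c$ there is an integer $H_c(h)$ such that

$$c+jv\text{ is filled}\iff j\le H_c(h).$$

The set of filled cells is invariant under the lattice $\Pi$ generated by the vectors $(ne_l,n\rho_l)$, $1\le l\le d$. Since $q>\rho_i$, these vectors and $v$ are linearly independent. So $\Pi+\mathbb Zv$ has finite index in $\mathbb Z^{d+1}$. Let $V'$ be a set of coset representatives that contains the cell $0$. Every cell has a unique expression $c+jv+w$ with $c\in V'$, $j\in\mathbb Z$ and $w\in\Pi$. Consequently, the vector $H(h)=(H_c(h))_{c\in V'}$ determines $h$, and

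(3.1) $$h\le g\iff H(h)\le H(g).$$

LEMMA 3.2. *The process $H(h_t)$ satisfies (i)–(iv) on $S'=H(\Omega_{n,\rho})$. Its speed is $f'=f/(q-\rho_i)$.*

PROOF. A jump at $y$ fills the cell $(y,h(y)+1)$ and its translates by $\Pi$. Since the new surface lies in $\Omega$, this cell was the first empty one on its line in direction $v$. So exactly one coordinate of $H$ increases, by one. To describe the rates, let $(y,k)=c+(H_c(h)+1)v$ be the first empty cell on the line through $c$. Then $H_c$ increases at rate

$$r'_c=\begin{cases}r_y(h),&\text{if }k=h(y)+1,\\0,&\text{otherwise.}\end{cases}$$

This proves (ii).

Let $Th(y)=h(y-e_i)+q$ be the translate of the crystal by $v$. The map $T$ is a bijection of $\Omega_{n,\rho}$ that preserves the rates $r'_c$, and $H(Th)=H(h)+\mathbf 1$. Also $T^nh=h+Q$, where $Q=n(q-\rho_i)$ is a positive integer. So $T$ has finitely many orbits, which proves (i).

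Suppose that $h\le g$ and $H_c(h)=H_c(g)$. The first empty cell $(y,k)$ is then the same for both. If $k=h(y)+1$, then $h(y)\le g(y)<k$ forces $g(y)=h(y)$. Now (c) and (3.1) give (iii).

If $H_c(h)<H_c(g)$ for some $c$, then $\{h<g\}$ is nonempty. By Lemma 3.1 it contains a site $y$ with $r_y(h)>0$. The cell $(y,h(y)+1)$ is filled in $g$ and empty in $h$, so its representative in $V'$ has the property required in (iv).

Finally, by the definition of $H_0$,

(3.2) $$0\le h(je_i)-jq<3K\qquad\text{for }j=H_0(h).$$

Since $h(je_i)-h(0)-j\rho_i$ is bounded uniformly in $j$ and $h\in\Omega_{n,\rho}$, so is $h(0)-(q-\rho_i)H_0(h)$. This identifies $f'$. $\square$

The slanted process is not exactly stationary when started from $\hat h$. The next lemma supplies an initial law that suits both processes.

LEMMA 3.3. *Let $h_0=\hat h+U$, where $U$ is independent of $\hat h$ and uniform on $\{0,\dots,K-1\}$. Then*

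$$\mathrm E\,e^{\theta H_0(h_t)}\le3\exp\big(f't(e^\theta-1)\big),\qquad\theta\in\mathbb R.$$

PROOF. Let $\Phi(h)=\mathrm E_h\exp(\theta[H_0(h_t)-H_0(h)])$, so that $\Phi\circ T=\Phi$.

Suppose first that the process starts from $\hat h$ plus an independent uniform element of $\{0,\dots,Q-1\}$. At every time its shape has law $\pi$, and $h_t(0)$ modulo $Q$ is uniform and independent of the shape. Since $T^nh=h+Q$, the orbit of $h_t$ under $T$ is stationary. This orbit is the shape of $H(h_t)$. By Lemma 3.2 and (1.3),

(3.3) $$\frac1Q\sum_{u=0}^{Q-1}\mathrm E\,\Phi(\hat h+u)\le\exp\big(f't(e^\theta-1)\big).$$

The numbers $u_j=jq-\hat h(je_i)$, $0\le j\le n$, increase from $0$ to $Q$ in steps of at least $K$. So the numbers $u_j+k$, with $0\le j<n$ and $0\le k<K$, are distinct elements of $\{0,\dots,Q-1\}$. Moreover,

$$T^{-j}(\hat h+u_j+k)=\hat h(\cdot+je_i)-\hat h(je_i)+k,$$

which has the law of $\hat h+k$. The left-hand side of (3.3) is therefore at least $(nK/Q)\,\mathrm E\Phi(h_0)\ge\frac13\mathrm E\Phi(h_0)$. Finally, $H_0(h_0)=0$, because $h_0(0)\ge0$ and $h_0(e_i)<2K$. $\square$

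3.3. *From time to space.*

LEMMA 3.4. *For all integers $L\ge1$ and all $s\ge0$,*

$$\pi\big(|h(Le_i)-h(0)-L\rho_i|\ge sK\sqrt L\,\big)\le12\,e^{-s^2/768}.$$

PROOF. Start the process as in Lemma 3.3 and take $t=L/f'$, so that $ft=(q-\rho_i)L\le3KL$. The shape of $h_t$ has law $\pi$. Put

$$X=h_t(Le_i)-h_t(0)-L\rho_i,\qquad X_1=H_0(h_t)-L,\qquad X_2=\frac{h_t(0)-h_0(0)-ft}{K}.$$

Then $X=(h_t(Le_i)-Lq)-KX_2-U$. The sequence $h_t(je_i)-jq$ has steps of size at most $3K$, so (3.2) gives $|h_t(Le_i)-Lq|\le3K(|X_1|+1)$. Hence

$$|X|/K\le3|X_1|+|X_2|+4.$$

By Lemma 3.3, by (1.3), and since $e^\theta-1-\theta\le\theta^2$ for $|\theta|\le1$,

$$\mathrm E\,e^{\theta X_l}\le3e^{3L\theta^2},\qquad l=1,2,\quad|\theta|\le1.$$

We may assume that $8\le s\le2\sqrt L$: the bound is trivial for $s<8$, and $|X|\le2KL$ always holds. Then $|X|\ge sK\sqrt L$ forces $|X_1|$ or $|X_2|$ to be at least $s\sqrt L/8$. Markov's inequality with $\theta=\pm s/(48\sqrt L)$ bounds each of the four one-sided probabilities by $3e^{-s^2/768}$. $\square$

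PROOF OF THEOREM 1.1. We use dyadic chaining. For $j\ge0$ with $2^j<\ell$, put $\ell_j=\ell/2^j$. A segment of level $j$ joins a point $y\in2^j\mathbb Z^d\cap\{0,\dots,\ell-1\}^d$ to some $y+2^je_i$. There are at most $d(2\ell_j)^d$ of them.

Call such a segment bad if $h(x)-\rho\cdot x$ changes along it by more than $sK\sqrt\ell\,\ell_j^{-1/4}$ in absolute value. By Lemma 3.4 and translation invariance, for $s\ge1$ the probability that some segment is bad is at most

$$\sum_j12d(2\ell_j)^d\exp\big(-s^2\ell_j^{1/2}/768\big)\le Ce^{-s^2/1536}.$$

Using binary expansions, every point of the box is joined to $0$ by at most $d$ segments of each level. If no segment is bad, then

$$W_\ell\le2dsK\sqrt\ell\sum_j\ell_j^{-1/4}\le CsK\sqrt\ell .$$

Rescaling $s$ gives (1.2). $\square$

3.4. *Infinite volume.* The process on $\mathbb Z^d$ is built from independent Poisson processes of marks, one at each site. Its shape is a Feller process on a compact space, and local functions form a core for the generator ([14], Chapter I).

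PROOF OF THEOREM 1.2. Choose $\rho_n\in\mathcal P\cap n^{-1}\mathbb Z^d$ converging to $\rho$, and let $\mu_\rho$ be a subsequential weak limit of $\pi_{n,\rho_n}$. It is translation invariant. It is stationary because the periodic and infinite generators agree on any given local function when $n$ is large. The bound (1.2) passes to the limit. The almost sure estimate follows from the Borel–Cantelli lemma, applied to the boxes $[-2^j,2^j]^d$ with $s$ a large multiple of $\sqrt{\log j}$.

Let $g_t$ be the process with initial shape of law $\mu_\rho$ and $g_0(0)=0$. The height at $(0,t)$ is determined by the marks and initial heights reached by backward chains of marks, in which consecutive sites lie within the range of $r$. The expected number of such chains of length $k$ is at most $(Ct)^k/k!$. So the law of $g_t(0)$ is the limit of its periodic counterparts. Theorem 1.4 and Fatou's lemma give $\mathrm E(g_t(0)-ft)^2\le ft$.

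Now let $h_0(x)=\lfloor\rho\cdot x\rfloor$, and drive $h$ and $g$ by the same marks. By the same count of chains, there is a constant $A$ such that, for $t\ge1$ and outside an event of probability $e^{-t}$, the height at $(0,t)$ depends on the initial state only in $B=[-At,At]^d$.

Put $W=\max_B|h_0-g_0|$. By (1.2), $\mathrm EW^2\le Ct$. On $B$, the function $h_0$ agrees with both $\min(h_0,g_0+W)$ and $\max(h_0,g_0-W)$, which belong to $\Omega$. Monotonicity gives $|h_t(0)-g_t(0)|\le W$ outside the exceptional event. On that event, $h_t(0)$ is at most the number of marks at $0$, so by the Cauchy–Schwarz inequality it contributes $O(1)$ to $\mathrm E(h_t(0)-ft)^2$. $\square$

**4. The Gates–Westcott model.** Assume the hypotheses of Theorem 1.3, and let $\sigma=\pm1$ be the sign of $1/\beta_0+1/\beta_2-2/\beta_1$. Constants in this section depend only on $\beta$.

Let $\nu_x$ be the number of neighbors strictly higher than $x$, and let $\eta_x=h(x)-h(x+1)$. The *restricted process* is that of Example 3 with $d=1$ and $\rho=0$. In it, a site is *blocked* when it stands $K$ units above a neighbor. Write $\mathcal L_K$, $\pi_K$ and $f_K$ for its generator, invariant measure and speed, and $\mathcal L$ for the unrestricted generator.

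We will show that blocking is exponentially rare in $K$. The first lemma separates $f_K$ from $\beta_1$, the growth rate of a steep staircase. The second combines this gap with (1.3).

4.1. *The speed.*

LEMMA 4.1. *There are $K_0$ and $\varepsilon>0$ such that $\sigma(f_K-\beta_1)\le-\varepsilon$ for all $n\ge3$ and $K\ge K_0$.*

PROOF. The numbers $1-\beta_1/(2\beta_2)$ and $\beta_1/(2\beta_0)$ exceed $1/2$, the first is less than 1, and the second minus the first has sign $\sigma$. Choose $a\in(1/2,1)$ strictly between them, and put

$$b_0=2a\beta_0,\qquad b_1=\beta_1,\qquad b_2=2(1-a)\beta_2.$$

Then $\sigma(b_j-\beta_1)<0$ for $j=0,2$.

Let $\lambda$ be small and of sign $\sigma$. Put $w_x=e^{\lambda h(x)}$ and

$$Z=\sum_xw_x,\qquad D=\sum_x|w_x-w_{x+1}|,\qquad B=\sum_xw_x1_{\{\nu_x\ne1\}},$$

$$F=\sum_x\big[a\,e^{\lambda\max(h(x),h(x+1))}+(1-a)\,e^{\lambda\min(h(x),h(x+1))}\big]=Z+\sigma(a-\tfrac12)D.$$

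A jump at $x$ changes $F$ by $(e^\lambda-1)w_x[(2-\nu_x)a+\nu_x(1-a)]$. Therefore, for some $c_1,C_1>0$,

(4.1) $$\mathcal LF=(e^\lambda-1)\sum_xb_{\nu_x}w_x\le\lambda\beta_1F-c_1|\lambda|(B+D)+C_1\lambda^2Z.$$

To remove the last term, take an integer $J\ge2$ with $|\lambda|J\le1$, and let

$$\Theta=\sum_xw_x\,\psi(\eta_x),\qquad\psi(j)=\max(J-|j|,0)^2.$$

Call $x$ regular if $\nu_x=\nu_{x+1}=1$ and $\eta_x\ne0$. The second difference of $\psi$ equals 2 for $0<|j|<J$ and is nonnegative for $|j|\ge J$. So for regular $x$,

$$\mathcal L(w_x\psi(\eta_x))\ge w_x\big(2\beta_11_{\{|\eta_x|<J\}}-CJ^2|\lambda|\big).$$

For other $x$, the left-hand side is at least $-CJ^2w_x$.

The irregular sites have total weight at most $3(B+D)$. Indeed, those with $\nu_x\ne1$ have weight $B$, and those with $\nu_{x+1}\ne1$ have weight at most $B+D$. For those with $\eta_x=0$, summing over bonds gives

$$\sum_xw_x1_{\{\eta_x=0\}}=\sum_xw_x(1-\nu_x)-\sigma D/2\le B+D.$$

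Also, $|\eta_x|\ge J$ implies $|w_x-w_{x+1}|\ge w_x|\lambda|J/2$. Hence

(4.2) $$\mathcal L\Theta\ge2\beta_1Z-\frac{4\beta_1D}{|\lambda|J}-CJ^2(B+D+|\lambda|Z).$$

Let $F'=F-A\lambda^2\Theta$, where $A=(C_1+2)/(2\beta_1)$. Choose $J$ with $4A\beta_1/J\le c_1/2$, and then choose $|\lambda|$ small. From (4.1), (4.2) and $0\le\Theta\le J^2Z$ we obtain

$$\mathcal LF'\le\lambda\beta_1F'-\lambda^2Z,\qquad(1-a)Z\le F'\le2Z.$$

A jump at $x$ changes $\Theta$ by at most $CJ^2w_x$ in absolute value. So, for small $|\lambda|$, it changes $F'$ by an amount of sign $\sigma$ and of size at most $Cw_x$. If $\sigma=1$, blocking can therefore only lower the drift of $F'$. If $\sigma=-1$, the blocked sites have total weight at most $2e^{-|\lambda|K}Z$, so blocking raises the drift by at most $\lambda^2Z/2$ once $K$ is large. In both cases,

$$\mathcal L_KF'\le(\lambda\beta_1-\lambda^2/4)F'.$$

Thus $\mathrm E\,e^{\lambda h_t(0)}$ grows at exponential rate at most $\lambda\beta_1-\lambda^2/4$. Jensen's inequality gives $\lambda f_K\le\lambda\beta_1-\lambda^2/4$. $\square$

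4.2. *Height differences.*

LEMMA 4.2. *There are $K_1,C,c>0$ such that $\pi_K(|\eta_x|\ge k)\le Ce^{-ck}$ for all $n\ge3$, $K\ge K_1$ and $k\ge0$.*

PROOF. Run the stationary restricted process for all real times. By symmetry, it suffices to bound an exponential moment of $\eta=h(0)-h(1)$.

*First case: $\sigma=-1$.* While $\eta>0$, site $0$ has rate at most $\beta_1$. It can then jump only at its marks with $u\le\beta_1$. Let $P_m$ count these marks in $(-m-1,0]$; this is a Poisson variable of mean $\beta_1(m+1)$. If $\eta>0$ at time $0$ and it last became positive during $(-m-1,-m]$, then at time $0$

$$\eta\le1+P_m-(h_0(1)-h_{-m}(1)).$$

By the Cauchy–Schwarz inequality and (1.3), for $\theta>0$,

$$\mathrm E\,e^{\theta\eta}\le1+e^\theta\sum_{m\ge0}\exp\Big(\tfrac12\beta_1(m+1)(e^{2\theta}-1)-\tfrac12f_Km(1-e^{-2\theta})\Big).$$

Since $f_K\ge\beta_1+\varepsilon$, this is bounded uniformly in $n$ and $K$ for a small fixed $\theta$.

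*Second case: $\sigma=1$.* Choose $\theta>0$ small and $\kappa\geq2$ large so that

$$\gamma:=\beta_1(1-e^{-\theta})(1-3e^{-\kappa})>(\beta_1-\varepsilon)(e^\theta-1),$$

and assume that $K\ge2\kappa/\theta$. Extend $h$ periodically, and put

$$g_j=e^{-\theta h(j)-\kappa j},\qquad G=\sum_{j\ge1}g_j,\qquad Y=G/g_0.$$

Site $j$ has rate at least $\beta_1$ unless $h(j-1)\le h(j)$ or $h(j)=h(j+1)+K$. In the first event $g_j\le e^{-\kappa}g_{j-1}$, and in the second $g_j\le e^{-\kappa}g_{j+1}$. When $Y>1$, these exceptional indices carry weight at most $e^{-\kappa}(g_0+2G)\le3e^{-\kappa}G$. Hence

(4.3) $$\mathcal L_KG\le-\gamma G\qquad\text{on }\{Y>1\}.$$

Let $E_m$ be the event that $Y>1$ throughout $[-m,0]$ but not throughout $[-m-1,0]$. The flat shape is recurrent and has $Y<1$, so these events cover $\{Y_0>1\}$ almost surely. Since $G$ is nonincreasing in time, on $E_m$ we have

$$Y_0\le\frac{G_0}{G_{-m}}\exp\big(\theta[h_0(0)-h_{-m-1}(0)]\big).$$

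By (4.3) and optional stopping, $\mathrm E[1_{E_m}G_0/G_{-m}]\le e^{-\gamma m}$. The Cauchy–Schwarz inequality and (1.3) now give

$$\mathrm E\,Y_0^{1/2}\le1+\sum_{m\ge0}\exp\Big(-\tfrac12\gamma m+\tfrac12f_K(m+1)(e^\theta-1)\Big)\le C,$$

because $f_K\le\beta_1-\varepsilon$. As $Y\ge e^{\theta\eta-\kappa}$, the lemma follows. $\square$

REMARK. For fixed $n$, Lemma 4.2 makes the measures $\pi_K$ tight. Any limit as $K\to\infty$ satisfies the balance equations of the unrestricted shape process, so it is the invariant measure of [2]. That measure therefore obeys the bound of Lemma 4.2, with constants independent of $n$.

PROOF OF THEOREM 1.3. Take $K=\lceil A\log(n+t)\rceil$ with $A$ large. Drive the unrestricted process $h$, started from $0$, and a stationary restricted process $g$ by the same marks, with $R=\beta_2$. Let $E$ be the event that some mark in $[0,t]$ falls on a site that is blocked in $g$. By Lemma 4.2 and the choice of $A$,

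$$\mathrm P(E)\le Cnt\,e^{-cK}\le C(n+t)^{-4}.$$

Outside $E$, the process $g$ follows the unrestricted rules up to time $t$. By monotonicity,

$$g_t-\max g_0\le h_t\le g_t-\min g_0,$$

so $W_n(h_t)\le W_n(g_0)+W_n(g_t)$. By Theorem 1.1, each term on the right has mean at most $CK\sqrt n$.

On $E$, the width $W_n(h_t)$ is at most the total number of marks, a Poisson variable of mean $\beta_2nt$. By the Cauchy–Schwarz inequality, $E$ contributes at most a constant to $\mathrm E\,W_n(h_t)$. $\square$
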